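\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\title{Structured and Outlier-Robust PCA over Arbitrary Polyhedra\\ via Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

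\begin{document}
\maketitle

\begin{abstract}
We study principal component analysis when the leading eigenvector is known to lie in a convex set $K\subseteq\R^d$. Statistically, the problem is governed by the Gaussian width $w$ of $K$, and about $w^2$ samples suffice. Known efficient algorithms either are tailored to a particular structure, such as sparsity, or assume a starting point that is already correlated with the answer. We give a polynomial-time algorithm that needs no starting point and works for every polyhedron $K$ described by a linear program. From $\widetilde O(w^4)$ samples on, it attains the error bound known for exhaustive search. It also tolerates a constant fraction of adversarial outliers, and it applies to phase retrieval. The exponent $4$ is optimal under the planted clique conjecture. If $K$ is instead given by a projection oracle, we prove that efficient algorithms need $\Omega(d)$ samples even when $w=O(\sqrt{\log d})$. The main tool is a geometric theorem: a polytope of Gaussian width $w$ that contains the origin and has an extended formulation of size $m$ lies in the convex hull of the origin and $m+1$ vectors of length $O(w\sqrt{\log m})$.
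\end{abstract}

\section{Introduction}

\subsection{Background}

When the dimension exceeds the number of samples, the top eigenvector of the sample covariance is not a consistent estimate of the true one~\cite{JL09}. Consistency can be restored by prior knowledge. Sparsity is the best understood example, but a principal component may instead be nonnegative, monotone along a partial order, convex, or of small total variation on a graph. Each of these says that it lies in a known polyhedron.

In \emph{structured PCA} we are given a convex set $K\subseteq\R^d$ and $N$ samples from the spiked covariance model $\cN(0,I+\rho vv^T)$, where $0<\rho\le1$ and $v\in K$ is a unit vector. We want $\hat v$ with small $\dist(\hat v,v):=\min\{\|\hat v-v\|,\|\hat v+v\|\}$. We also allow outliers, in the strong contamination model (see~\cite{DKKLMS16}).

\begin{definition}
A data set of size $N$ is \emph{$\eps$-corrupted} if it is obtained from $N$ independent samples by an adversary who sees all of them and overwrites at most $\eps N$ with values of its choice.
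\end{definition}

The statistical side of the problem is well developed~\cite{DMR14,YN20,CLM21}. Let $B$ be the Euclidean unit ball, and let $W(Q)=\E\sup_{x\in Q}\ip gx$, with $g\sim\cN(0,I)$, be the Gaussian width of a set $Q$. Put
\[ w=\max\{1,\,W(K\cap 2B)\}. \]
For a convex cone $K$ and $N\ge w^2$, the unit vector in $K$ of largest empirical variance has squared error $O(w/(\rho\sqrt N))$~\cite{YN20}. So $O(w^2/\rho^2)$ samples give small constant error, whatever the dimension. Computing that vector is NP-hard in general.

The algorithmic side is much less complete. For general cones, the known method is projected power iteration~\cite{DMR14,YN20}. Its guarantee assumes a start $u_0$ with $\ip{u_0}{v}\ge c_0$, and it degrades with $1/c_0$. A random start gives $c_0\approx d^{-1/2}$, which brings back the dimension. A net of starting points can have size exponential in $w^2$. For $k$-sparse vectors one can initialize from the large entries of the sample covariance, using about $k^2$ samples in place of $k$. Wang, Lou and Pananjady~\cite{WLP23} asked whether the algorithms and barriers of sparse PCA extend to other structures, and studied families of sparse supports in an orthonormal basis. A general constraint comes with no such basis. This leaves the following question.
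\begin{center}\emph{For a general constraint $K$, can structured PCA be solved in polynomial time\\ from a number of samples governed by $w$ rather than by $d$?}\end{center}

\subsection{Our Results and Techniques}

The answer is yes for every polyhedron with a compact description, and no if $K$ is a black box. A \emph{formulation of size $m$} of $K$ is a system of $m\ge1$ linear inequalities, possibly in additional variables, whose solution set has $K$ as an affine image. All of the examples above have formulations of polynomial size. Throughout, $\ell=\ln(2md)$, and $C$ is a sufficiently large absolute constant.

\begin{theorem}[Structured PCA]\label{thm:pca}
Let $K\subseteq\R^d$ be any polyhedron, given by a formulation of size $m$, and let $v\in K$ be a unit vector. There is a polynomial-time algorithm that, on input $K$ and $N\ge C\ell^3w^4/\rho^2$ samples from $\cN(0,I+\rho vv^T)$, returns $\hat v$ such that, with probability at least $9/10$,
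\[ \dist(\hat v,v)^2=O\big(w/(\rho\sqrt N)\big). \]
\end{theorem}

This is the error bound of exhaustive search, with no logarithmic loss. The algorithm needs neither $\rho$ nor $w$. It computes one eigenvector and solves $O(\log N)$ linear programs. For example, the cone of $\sqrt d\times\sqrt d$ arrays that increase along both rows and columns has exponentially many extreme rays, but it has $O(d)$ facets and $w=\mathrm{polylog}(d)$~\cite{CGS18}. So $\mathrm{polylog}(d)/\rho^2$ samples suffice for it.

The exponent $4$ cannot be lowered. The $\ell_1$ ball of radius $\sqrt k$ contains all $k$-sparse unit vectors, has a formulation of size $2d+1$, and has $w^2=O(k\log d)$. Under the planted clique conjecture, sparse PCA cannot be solved in polynomial time from $k^{2-\Omega(1)}/\rho^2$ samples when $k\ll\sqrt d$~\cite{GMZ17,BB19}; see also~\cite{BR13}. Thus, up to logarithms, no compact polyhedral constraint needs more than the quadratic blow-up from $w^2$ to $w^4$ that is familiar from sparsity.

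In the presence of outliers we prove the following. Let $w_v\ge1$ be an upper bound on the width of the intersection of $B$ with the tangent cone of $K$ at $v$.

\begin{theorem}[Robust Structured PCA]\label{thm:robust}
Let $K$ and $v$ be as above and let $0<\eps\le1/4$. There is a polynomial-time algorithm that, on input $K$, $\eps$ and an $\eps$-corrupted set of $N\ge C\ell^3w^4/\eps^6$ samples, returns $\hat v$ with $\dist(\hat v,v)=O(\eps\ln(1/\eps)/\rho)$ with probability at least $9/10$. If $K=-K$, then $N\ge C\ell^3w_v^4/\eps^2$ samples suffice.
\end{theorem}

Both theorems follow from Theorem~\ref{thm:main}, which adapts to the local width of $K$ at $v$. They hold in a more general model that includes phase retrieval (Definition~\ref{def:model}). There they supply the starting point that is assumed in~\cite{Sol19}.

Projected power methods access $K$ only through projections. Our last result shows that no method of this kind can have the above guarantees. An \emph{oracle} for $K$ answers a query $q$ with the point of $K$ nearest to $q$ and with a maximizer of $\ip q\cdot$ on $K$. In particular it solves membership and separation.

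\begin{theorem}[Oracle Lower Bound]\label{thm:oracle}
Let $d\ge25$, $1\le k\le d$, $0<\rho\le1$ and $N\le d/400$. There is a distribution over polytopes $K$ with $W(K)\le2\sqrt k+1$, oracles for $K$, and unit vectors $v\in K$ with the following property. Any algorithm that uses $N$ uncorrupted samples and $J$ oracle queries, and outputs a unit vector $\hat v$, has $|\ip{\hat v}{v}|\le\sqrt{k/d}$ except with probability $(4J+2)e^{-k/8}+2e^{-d/800}$.
\end{theorem}

For $J=\mathrm{poly}(d)$ we may take $k=O(\log d)$. Then $w=O(\sqrt{\log d})$, and yet $\Omega(d)$ samples are necessary.

The upper bounds rest on a statement about polytopes (Theorem~\ref{thm:dict}): \emph{a polytope of width $W$ that contains the origin and has a formulation of size $m$ lies in the convex hull of the origin and $m+1$ vectors of length $O(W\sqrt{\log m})$.} Conversely, any such hull has width $O(W\log m)$. So a compact polyhedral constraint is, up to logarithms, an $\ell_1$ constraint in some dictionary of polynomial size. The algorithm never has to find this dictionary.

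\subsection{Related Work}

\paragraph{Structured PCA.} Cone constraints were studied by Deshpande, Montanari and Richard~\cite{DMR14} in the spiked Wigner model, and by Yi and Neykov~\cite{YN20} in the spiked covariance model. These are the closest earlier works. Cai, Li and Ma~\cite{CLM21} give minimax bounds for general constraints through a nonconvex estimator. Following a convex relaxation by power iterations is a standard plan in sparse PCA~\cite{WLL14}. To our knowledge, no earlier polynomial-time algorithm for general polyhedra has sample complexity polynomial in $w$ and $\ell$ without a warm start, even in the absence of outliers.

\paragraph{Robust estimation.} Optimizing over nearly uniform sample weights goes back to~\cite{DKKLMS16}, and we shrink the error by recentering, as in~\cite{CDG19}. Robust sparse PCA was solved in~\cite{BDLS17} using semidefinite programming. Diakonikolas, Karmalkar, Kane, Price and Stewart~\cite{DKKPS19} showed that sparse test matrices of bounded Frobenius norm, which need not be positive semidefinite, suffice to expose outliers. We use this idea, and it is the reason that our programs are linear. Reducing robust sparse PCA with a warm start to mean estimation appears in~\cite{DKKPP24}.

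\paragraph{Extended formulations.} Multiplying pairs of linear constraints is due to Sherali and Adams~\cite{SA90} and Lov\'asz and Schrijver~\cite{LS91}. The proof of Theorem~\ref{thm:dict} combines the dual multipliers of Yannakakis~\cite{Yan91} with a level-one inequality in the style of Talagrand~\cite{Tal96}. Fawzi~\cite{Faw21} applied hypercontractivity to such multipliers to rule out small polyhedral approximations, in width, of the semidefinite cone; see also~\cite{CLRS16}. The majorizing measure theorem~\cite{Tal14} gives a convex hull representation for an arbitrary set, but with no polynomial bound on the number of vectors.

\subsection{Paper Organization}
Section~\ref{sec:alg} explains the algorithm informally, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:dict} proves the geometric results. Section~\ref{sec:pca} analyzes the algorithm, with the concentration arguments placed in Appendix~\ref{app:good}. Section~\ref{sec:oracle} proves the lower bound.

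\section{Algorithms}\label{sec:alg}

Let $S$ be the empirical mean of $xx^T-I$, so that $S=\rho vv^T+\text{noise}$.

\paragraph{The Relaxation.} We would like to maximize $\ip MS$ over the matrices $M=xx^T$ with $x\in K\cap B$. We replace $B$ by a polytope, multiply every pair of inequalities in the formulation, and treat each product of two variables as a new variable. We also require $\|M\|_F\lesssim1$. This gives a polytope $\cM$ of matrices.

The issue is whether $\cM$ contains matrices that correlate with the noise. Theorem~\ref{thm:dict} writes every $x\in K\cap B$ as $\sum_a\lambda_aa$, over polynomially many unit vectors $a$, with $\lambda_a\ge0$ and $\sum_a\lambda_a\le L=\widetilde O(w)$. The coefficients $\lambda_a$ are \emph{affine} functions of the variables of the formulation, so the relaxation respects this decomposition. Hence each $M\in\cM$ is a combination of the matrices $ab^T$ with total weight at most $L^2$. Each $ab^T$ has correlation $\widetilde O(N^{-1/2})$ with the noise, and so $N=\widetilde O(w^4/\rho^2)$ samples are enough.

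\paragraph{Initialization.} To handle outliers we score $M$ by its smallest value over all ways of discarding an $\eps$ fraction of the data. A spurious matrix scores low, because the outliers can be discarded. The matrix $vv^T$ scores high, because inserted points cannot contribute negative variance. The best matrix is therefore close to $vv^T$.

\paragraph{Refinement.} Given $u$ within distance $r$ of $v$, we take one projected power step with reweighted data. The weights are chosen to make $S$ close to the current rank-one estimate when tested against the relaxation of the part of $K$ near $u$. This limits the variance that outliers can add along the possible error directions. We also limit the variance that they add along $u$. By the Cauchy--Schwarz inequality they then barely affect the step, and the error halves. The local relaxation depends on the data through $u$, but a single dictionary covers all $u$ and $r$, so the samples can be reused.

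\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic Notation.} We write $\|\cdot\|$ for the Euclidean norm, and $\ip{\cdot}{\cdot}$ for the inner product of vectors or of matrices. Constants in $O(\cdot)$ are absolute. We fix
\[ r_0=1/200,\qquad \beta=10^{-7},\qquad c=10^{-9}, \]
and make no attempt to optimize them. As is customary, we ignore numerical precision. The estimates below leave enough slack to round all iterates to polynomially many bits.

For $v\in K$ and $\delta>0$, the set of local directions and the \emph{local width} are
\[ T_\delta=\{(x-v)/\delta: x\in K,\ \|x-v\|\le\delta\},\qquad w(\delta)=\max\{1,W(T_\delta)\}. \]
By convexity, $T_R\subseteq T_\delta$ for $R\ge\delta$. So $w(\delta)$ is nonincreasing. Also $w(\delta)\le w_v$.

\paragraph{The Model.} We work with a slight generalization of the spiked covariance model.

\begin{definition}\label{def:model}
A sample is a pair $(x,s)\in\R^d\times[0,1]$ with $x=\xi v+g^\perp$. Here $g^\perp\sim\cN(0,I-vv^T)$ is independent of $(\xi,s)$, we have $\E e^{t\xi}\le e^{t^2}$ for all $t\in\R$, and $\rho:=\E[s(\xi^2-1)]>0$. Outliers are arbitrary elements of $\R^d\times[0,1]$.
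\end{definition}

The matrix $Y=s(xx^T-I)$ has mean $\rho vv^T$. Also $\E\xi=0$, $\E\xi^2\le2$ and $\rho\le2$. The spiked covariance model is the case $s=1$, $\xi\sim\cN(0,1+\rho)$. In phase retrieval we observe $x\sim\cN(0,I)$ and $|\ip xv|$. Taking $s=\mathbf 1\{|\ip xv|>1\}$ then gives $\rho=\sqrt{2/(\pi e)}$.

\paragraph{Formulations.} A formulation of size $m$ of $Q$ is a pair $(Z,\Pi)$, where $Z=\{z:\sigma_1(z),\dots,\sigma_m(z)\ge0\}$ is nonempty, the $\sigma_i$ and $\Pi$ are affine, and $\Pi(Z)=Q$. An equation counts as two inequalities. We set $\sigma_0=1$. By Farkas' lemma, an affine function that is nonnegative on $Z$ is a nonnegative combination of $\sigma_0,\dots,\sigma_m$.

\begin{fact}[\cite{BN01}]\label{fact:ball}
In every dimension $n$ one can efficiently construct a formulation of size $O(n)$ of a polytope $P$ with $B\subseteq P\subseteq(1+c)B$.
\end{fact}

We write $P$ for this polytope in $\R^d$, and $P_F$ for the one in $\R^{d\times d}$ with the Frobenius norm. Let $(Z_K,\Pi_K)$ and $(Z_P,\Pi_P)$ be the formulations of $K$ and $P$. Define
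\[ Q(u,r)=K\cap(u+rP),\qquad D(u,r)=\frac{Q(u,r)-Q(u,r)}{6r}\subseteq B. \]
When $Q(u,r)$ is nonempty, we always use for it the formulation
\[ Z(u,r)=\{(z,\zeta)\in Z_K\times Z_P:\ \Pi_K(z)=u+r\Pi_P(\zeta)\} \]
with the map $\Pi_K(z)$. Its size is $m+O(d)$. For $D(u,r)$ we use $Z(u,r)\times Z(u,r)$ with the map $(\Pi_K(z)-\Pi_K(z'))/(6r)$.

\begin{definition}
Let $(Z,\Pi)$ be a formulation of $Q\subseteq\R^d$. Consider the symmetric bilinear forms $\Lambda$ on affine functions of $z$ such that $\Lambda(1,1)=1$ and $\Lambda(\sigma_i,\sigma_j)\ge0$ for all $0\le i,j\le m$. The \emph{relaxation} $\cM(Q)$ is the set of matrices $(\Lambda(\Pi_j,\Pi_k))_{j,k\le d}$ that arise from such forms and lie in $P_F$.
\end{definition}

The set $\cM(Q)$ is a polytope with an explicit formulation of polynomial size. Taking $\Lambda(f,f')=f(z)f'(z)$ shows that $xx^T\in\cM(Q)$ for all $x\in Q\cap B$.

\section{Small Formulations Have Small Dictionaries}\label{sec:dict}

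\begin{definition}
Let $A$ be a finite set of unit vectors and $L\ge0$. A formulation $(Z,\Pi)$ is \emph{$(A,L)$-decomposable} if there are affine functions $\lambda_a$, $a\in A$, such that on $Z$
\[ \Pi=\sum_{a\in A}\lambda_a\,a,\qquad\lambda_a\ge0,\qquad\sum_{a\in A}\lambda_a\le L. \]
We let $\cF(A,L)$ be the set of matrices $M=\sum_{a,b\in A}c_{ab}\,ab^T$ with $\sum_{a,b}|c_{ab}|\le L^2$ and $\|M\|_F\le2$.
\end{definition}

\begin{theorem}\label{thm:dict}
Let $(Z,\Pi)$ be a formulation of size $m$ of a polytope $Q$ with $0\in Q$, and let $W=W(Q)$. Then $(Z,\Pi)$ is $(A,L)$-decomposable with $|A|\le m+1$ and $L=W(2\sqrt{\ln m}+8)$.
\end{theorem}

\begin{proof}
Let $h(g)=\max_{x\in Q}\ip gx\ge0$. By linear programming duality, for every $g$ there are $\mu_i(g)\ge0$ such that
\begin{equation}\label{eq:dual}
h(g)-\ip g{\Pi(z)}=\sum_{i=1}^m\mu_i(g)\sigma_i(z)\qquad\text{for all }z\in Z.
\end{equation}
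Taking the solution of least norm makes the $\mu_i$ measurable. Drop the terms in which $\sigma_i$ vanishes identically on $Z$. If $\sigma_i$ is unbounded on $Z$ then $\mu_i=0$, because the left side is bounded, so drop those terms too. Rescale the others so that $\max_Z\sigma_i=1$. Evaluating \eqref{eq:dual} at a maximizer of $\sigma_i$ gives
\[ 0\le\mu_i(g)\le H(g):=h(g)+h(-g). \]

Now let $g\sim\cN(0,I)$. The function $H(g)=\max_{x,x'\in Q}\ip g{x-x'}$ has mean $2W$ and is $\mathrm{diam}(Q)$-Lipschitz. Considering a diameter of $Q$ gives $2W\ge\sqrt{2/\pi}\,\mathrm{diam}(Q)$. By the Gaussian Poincar\'e inequality, $\E H^2\le4W^2(1+\pi/2)\le16W^2$. Hence $h$ and all the $\mu_i$ have $L^2$ norm at most $4W$.

Put $\bar\mu_i=\E\mu_i(g)$, $b_i=\E[g\mu_i(g)]$ and $b_0=\E[gh(g)]$. We average \eqref{eq:dual}, first as it stands and then after multiplying it by $g$. This gives, on $Z$,
\begin{equation}\label{eq:avg}
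\sum_{i\ge1}\bar\mu_i\sigma_i=W,\qquad\qquad\Pi=b_0-\sum_{i\ge1}\sigma_ib_i .
\end{equation}
By Cauchy--Schwarz, $\|b_0\|\le4W$. For $i\ge1$ we use that $\mu_i$ is nonnegative. Let $a$ be a unit vector and $t=2\sqrt{\ln m}$. Since $\E(\ip ag-t)_+^2\le e^{-t^2/2}$,
\[ \ip a{b_i}\le t\bar\mu_i+\E\big[(\ip ag-t)_+\,\mu_i(g)\big]\le t\bar\mu_i+4We^{-t^2/4}=t\bar\mu_i+4W/m. \]
So $\|b_i\|\le t\bar\mu_i+4W/m$. Take as dictionary the directions of the nonzero vectors among $b_0$ and the $-b_i$, with coefficients $\|b_0\|$ and $\|b_i\|\sigma_i$. By \eqref{eq:avg} and $0\le\sigma_i\le1$, the coefficients sum to at most $4W+tW+4W$.
\end{proof}

The next lemma says that the relaxation inherits the decomposition.

\begin{lemma}\label{lem:square}
If the formulation of $Q$ is $(A,L)$-decomposable, then $\cM(Q)\subseteq\cF(A,L)$.
\end{lemma}

\begin{proof}
Let $M\in\cM(Q)$ come from $\Lambda$. By Farkas' lemma, $\Lambda(f,f')\ge0$ whenever $f$ and $f'$ are nonnegative on $Z$. If $f$ vanishes on $Z$, we apply this to $\pm f$. It follows that $f$ lies in the span of the $\sigma_i$, and that $\Lambda(f,f')=0$ for all $f'$ in this span. Each coordinate of $\Pi-\sum_a\lambda_aa$ vanishes on $Z$, so $M=\sum_{a,b}\Lambda(\lambda_a,\lambda_b)\,ab^T$. These coefficients are nonnegative. With $\lambda=\sum_a\lambda_a$, their sum is
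\[ \Lambda(\lambda,\lambda)=L^2-\Lambda(L-\lambda,L+\lambda)\le L^2. \]
Finally, $\|M\|_F\le2$ because $M\in P_F$.
\end{proof}

Finally, one dictionary serves all the local problems that the algorithm may meet.

\begin{lemma}\label{lem:uniform}
Let $v\in K$ and $\delta>0$. There are $A$ with $|A|=O(m+d)$ and $L=O(w(\delta)\sqrt\ell)$ such that $\big(Z(u,r),(\Pi_K-v)/r\big)$ is $(A,L)$-decomposable for all $r\ge\delta$ and all $u$ with $\|u-v\|\le r$.
\end{lemma}

\begin{proof}
The image of $Z(v,\delta)$ under $(\Pi_K-v)/\delta$ contains $0$ and lies in $2T_{2\delta}$, so its width is at most $2w(\delta)$. Theorem~\ref{thm:dict} gives a dictionary $A$ and coefficients $\lambda_a$ for it, with sum $O(w(\delta)\sqrt\ell)$.

Given $u$ and $r$, choose $z_0\in Z_K$ and $\zeta_0\in Z_P$ with $\Pi_K(z_0)=v$ and $\Pi_P(\zeta_0)=(u-v)/r$. Let $\theta=\delta/(2r)\le1$, and define the affine map
\[ \phi(z,\zeta)=(z',\zeta')=\big(z_0+\theta(z-z_0),\ (\zeta+\zeta_0)/2\big). \]
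If $(z,\zeta)\in Z(u,r)$, then $(z',\zeta')\in Z_K\times Z_P$ by convexity, and
\[ \Pi_K(z')-v=\theta(\Pi_K(z)-v)=\theta r\big(\Pi_P(\zeta)+\Pi_P(\zeta_0)\big)=\delta\,\Pi_P(\zeta'). \]
So $\phi$ maps $Z(u,r)$ into $Z(v,\delta)$, and $(\Pi_K(z)-v)/r=2(\Pi_K(z')-v)/\delta$. The functions $2\lambda_a\circ\phi$ are the required coefficients.
\end{proof}

\section{Robust Structured PCA}\label{sec:pca}

Let $(x_i',s_i')$, $i\le N$, be the observed, possibly corrupted, data. Define
\[ \Delta=\Big\{p\in\R^N:\ 0\le p_i\le\frac1{(1-\eps)N},\ \sum_ip_i=1\Big\},\qquad S_p=\sum_ip_i\,s_i'\big(x_i'x_i'^T-I\big). \]
When $\eps=0$, the set $\Delta$ is a single point. Each nested optimization in Algorithm~\ref{alg:main} is bilinear over polytopes with explicit formulations. It becomes one linear program after dualizing the inner problem.

\begin{algorithm}[ht]
\caption{Structured PCA via Linear Programming}\label{alg:main}
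\begin{algorithmic}[1]
\Procedure{Structured-PCA}{$K,\eps$, data}
\State Find $\widehat M\in\cM(Q(0,1))$ maximizing $\min_{p\in\Delta}\ip M{S_p}$.
\State Let $\tilde u$ be a unit eigenvector for the largest eigenvalue of $\widehat M$.
\State Pick any $u_0\in Q(\tilde u,r_0/4)$. If there is none, \Return $\tilde u$.
\For{$t=0,\dots,\lceil\log_2N\rceil-1$} $u_{t+1}\gets\Call{Refine}{u_t,\,r_02^{-t}}$
\EndFor
\State \Return the last iterate.
\EndProcedure
\Procedure{Refine}{$u,r$}
\State Let $\bar u=u/\|u\|$ and $\kappa=\min_{p\in\Delta}\bar u^TS_p\bar u$. If $\kappa\le0$, \Return $u$.
\State Among $p\in\Delta$ with $\bar u^TS_p\bar u\le(1+\beta r)\kappa$, find one minimizing\label{step:weights}
\[ \Phi(p)=\max_{M\in\cM(D(u,r))}\ip M{S_p-\kappa\bar u\bar u^T}. \]
\State Let $y=S_p\bar u/\kappa$. \Return $u'\in Q(u,r)$ minimizing $\max_{a\in D(u,r)}\ip a{y-u'}$.
\EndProcedure
\end{algorithmic}
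\end{algorithm}

We first treat symmetric $K$, and remove this assumption in Section~\ref{sec:general}.

\begin{theorem}\label{thm:main}
Let $K=-K$ be given by a formulation of size $m$, let $v\in K$ be a unit vector, and let $0<\delta\le1$. Suppose that the data are an $\eps$-corrupted set of $N$ samples from the model of Definition~\ref{def:model}, and that one of the following holds:
\begin{itemize}
\item[(a)] $\eps=0$ and $N\ge C\big(\ell^3w(1)^4+w(\delta)^2/\delta^2\big)/\rho^2$;
\item[(b)] $0<\eps\le1/4$, $\delta\ge C\eps\ln(1/\eps)/\rho$ and $N\ge C\ell^3w(\delta)^4/(\rho\delta)^2$.
\end{itemize}
Then with probability at least $9/10$, Algorithm~\ref{alg:main} returns $\hat v$ with $\dist(\hat v,v)\le5\delta$.
\end{theorem}

The parameter $\delta$ is not an input, so the bound holds for the best admissible $\delta$. In both cases $\eps\le c\rho\delta$.

\subsection{Proof of Theorem~\ref{thm:main}}

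We first isolate what is needed from the samples before corruption. Let $Y_i=s_i(x_ix_i^T-I)$ be formed from those samples, and let
\[ U=B\cap2\conv\big(T_\delta\cup-T_\delta\cup\{v,-v\}\big). \]
Since $K=-K$, neither $U$ nor $w(\delta)$ changes when $v$ is replaced by $-v$.

\begin{definition}\label{def:good}
The samples are \emph{$\eta$-stable} for a set $\cF$ of matrices if
\[ \Big|\frac1N\sum_i(1-q_i)\ip M{Y_i-\rho vv^T}\Big|\le\eta \]
for all $M\in\cF$ and all $q\in[0,1]^N$ with $\sum_iq_i\le2\eps N$. They are \emph{good} if:
\begin{itemize}
\item[(i)] they are $c\rho$-stable for $\cM(Q(0,1))$;
\item[(ii)] they are $c\rho\delta$-stable for $\{ab^T:a,b\in U\}$;
\item[(iii)] when $\eps>0$, they are $c\rho\delta$-stable for $\cM(D(u,r))$ whenever $r\ge\delta$ and $\dist(u,v)\le r$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:good}
Under the hypotheses of Theorem~\ref{thm:main}, the samples are good with probability at least $9/10$.
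\end{lemma}

This is proved in Appendix~\ref{app:good}. From now on the samples are good, and the argument is deterministic. The two parts of the algorithm have the following guarantees.

\begin{proposition}\label{prop:init}
The point $u_0$ exists, and $\dist(u_0,v)\le r_0$.
\end{proposition}

\begin{proposition}\label{prop:refine}
If $u\in K$, $\delta\le r\le r_0$ and $\dist(u,v)\le r$, then \textsc{Refine}$(u,r)$ returns $u'\in K$ with $\dist(u',v)\le r/2$.
\end{proposition}

These imply the theorem. Let $r_t=r_02^{-t}$, and let $t^*$ be the first index with $r_{t^*}<\delta$. The bound on $N$ gives $\delta\ge1/N$, so $t^*\le\lceil\log_2N\rceil$. By induction, $\dist(u_{t^*},v)\le r_{t^*}<\delta$. Each later step stays in $u_t+r_tP$ and so moves by at most $2r_t$. These moves add up to at most $4\delta$.

To prove the propositions, we separate the outliers' contribution to $S_p$. Let $\cC$ be the set of corrupted indices, and let $p^*\in\Delta$ be uniform on its complement. For $p\in\Delta$ put
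\[ R_p=\sum_{i\in\cC}p_is_i'\,x_i'x_i'^T\succeq0. \]

\begin{lemma}\label{lem:split}
Suppose that the samples are $\eta$-stable for $\cF$, where $\eta\ge\eps$. Then
\begin{align}
|\ip M{S_{p^*}-\rho vv^T}|&\le2\eta&&\text{for all }M\in\cF,\label{eq:clean}\\
|a^T(S_p-\rho vv^T-R_p)b|&\le8\eta&&\text{for all }p\in\Delta\text{ and }a,b\in B\text{ with }ab^T\in\cF.\label{eq:split}
\end{align}
\end{lemma}

\begin{proof}
For $p\in\Delta$ we have $\sum_{i\in\cC}p_i\le\eps/(1-\eps)\le2\eps$, and
\[ S_p-\rho vv^T-R_p=\sum_{i\notin\cC}p_i(Y_i-\rho vv^T)-\sum_{i\in\cC}p_i(s_i'I+\rho vv^T). \]
Set $q_i=1-(1-\eps)Np_i$ for $i\notin\cC$, and $q_i=1$ for $i\in\cC$. Then $q\in[0,1]^N$ and $\sum_iq_i\le2\eps N$. So the first sum has inner product at most $\eta/(1-\eps)\le2\eta$, in absolute value, with any $M\in\cF$. The second sum is zero for $p=p^*$. In general it has operator norm at most $6\eps\le6\eta$.
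\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:init}]
We use Lemma~\ref{lem:split} with condition (i) and $\eta=c\rho$. The matrix $vv^T$ lies in $\cM(Q(0,1))$. By \eqref{eq:split} and $R_p\succeq0$, we have $v^TS_pv\ge\rho-8\eta$ for every $p\in\Delta$. By \eqref{eq:clean} and the optimality of $\widehat M$,
\[ \rho\,v^T\widehat Mv+2\eta\ge\ip{\widehat M}{S_{p^*}}\ge\min_{p\in\Delta}\ip{\widehat M}{S_p}\ge\rho-8\eta. \]
Thus $v^T\widehat Mv\ge1-10c$. Since $\|\widehat M\|_F\le1+c$, it follows that $\|\widehat M-vv^T\|_F^2\le23c$.

Let $G=vv^T-\tilde u\tilde u^T$. By the choice of $\tilde u$ we have $\ip G{\widehat M}\le0$, so
\[ \tfrac12\|G\|_F^2=\ip G{vv^T}\le\ip G{vv^T-\widehat M}\le\sqrt{23c}\,\|G\|_F. \]
Hence $\dist(\tilde u,v)\le\|G\|_F\le2\sqrt{23c}\le r_0/4$. So $Q(\tilde u,r_0/4)$ contains $v$ or $-v$, and each of its points is within $r_0/2+r_0/4$ of that vector.
\end{proof}

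\begin{proof}[Proof of Proposition~\ref{prop:refine}]
Replacing $v$ by $-v$ if necessary, assume that $\|u-v\|\le r$. Write $Q=Q(u,r)$, $D=D(u,r)$ and $\eta=c\rho\delta\le c\rho r$.

\emph{All relevant directions lie in $U$.} We have $v\in Q\subseteq v+3rB$. So $(Q-v)/(3r)\subseteq T_{3r}\subseteq T_\delta$, and $D\subseteq(T_\delta-T_\delta)/2\subseteq U$. Also $u\in v+rT_\delta$ and $(1+r)/\|u\|\le2$, so $\bar u\in U$. By condition (ii), Lemma~\ref{lem:split} applies to $ab^T$ for all $a,b\in D\cup\{\bar u\}$.

\emph{The scale $\kappa$ is accurate.} Let $\alpha=\ip{\bar u}v$. Then $\alpha>0$ and $1-\alpha^2\le r^2$. By \eqref{eq:split}, $\bar u^TS_p\bar u\ge\rho\alpha^2-8\eta$ for all $p\in\Delta$. By \eqref{eq:clean}, $\bar u^TS_{p^*}\bar u\le\rho\alpha^2+2\eta$. Therefore
\begin{equation}\label{eq:kappa}
|\kappa-\rho\alpha^2|\le8\eta,\qquad\bar u^TS_{p^*}\bar u\le\kappa+10\eta.
\end{equation}
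In particular $|\kappa-\rho|\le\rho r$, and so $\rho/2\le\kappa\le2\rho$. Since $\|\bar u\bar u^T-vv^T\|_F\le\sqrt2\,r$, we also get
\begin{equation}\label{eq:center}
\|\kappa\bar u\bar u^T-\rho vv^T\|_F\le3\rho r.
\end{equation}

\emph{The outliers have little effect.} Let $p$ be the weights chosen in Step~\ref{step:weights}. We claim that
\begin{equation}\label{eq:outliers}
|a^TR_p\bar u|\le6\sqrt\beta\,\rho r\qquad\text{for all }a\in D.
\end{equation}
If $\eps=0$ then $R_p=0$, so assume $\eps>0$. We have $10\eta\le\beta r\kappa$, so \eqref{eq:kappa} shows that $p^*$ is feasible in Step~\ref{step:weights}. Matrices in $\cM(D)$ have Frobenius norm at most $2$. Hence condition (iii), \eqref{eq:clean} and \eqref{eq:center} give
\[ \Phi(p)\le\Phi(p^*)\le2\eta+6\rho r\le7\rho r. \]
For $a\in D$ we have $aa^T\in\cM(D)$. By \eqref{eq:split} and \eqref{eq:center},
\[ a^TR_pa\le a^T(S_p-\rho vv^T)a+8\eta\le\Phi(p)+3\rho r+8\eta\le11\rho r. \]
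By the constraint in Step~\ref{step:weights}, \eqref{eq:split} and \eqref{eq:kappa},
\[ \bar u^TR_p\bar u\le(1+\beta r)\kappa-\rho\alpha^2+8\eta\le2\beta\rho r+16\eta\le3\beta\rho r. \]
Since $R_p\succeq0$, the Cauchy--Schwarz inequality gives \eqref{eq:outliers}.

\emph{The step halves the error.} Let $a\in D$. By \eqref{eq:split} and \eqref{eq:outliers}, $|\ip a{S_p\bar u-\rho\alpha v}|\le8\eta+6\sqrt\beta\rho r$. By \eqref{eq:kappa}, $|\rho\alpha-\kappa|\le\rho r^2+8\eta$. Dividing by $\kappa\ge\rho/2$, we obtain
\[ |\ip a{y-v}|\le\big(32c+12\sqrt\beta+2r_0\big)r\le r/48. \]
Since $v\in Q$ and $D=-D$, the minimizer $u'$ also satisfies $|\ip a{y-u'}|\le r/48$ for all $a\in D$. Now take $a=(u'-v)/(6r)\in D$. This gives $\|u'-v\|^2/(6r)\le r/24$, that is, $\|u'-v\|\le r/2$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:pca} and~\ref{thm:robust}}\label{sec:general}

Let $K$ be an arbitrary polyhedron containing $v$. Put $K_1=K\cap P$, find any $x_0\in K_1$, and let
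\[ K'=(K_1-K_1)+[-x_0,x_0]. \]
The set $K'$ is symmetric, contains $v=(v-x_0)+x_0$, and has a formulation of size $O(m+d)$. Since $K_1\subseteq K\cap2B$, we have $W(K')\le2w+2\le4w$. Width is invariant under translation, so the local width of $K'$ at $v$ satisfies $w(\delta)\le4w/\delta$ for $\delta\le1$. We run Algorithm~\ref{alg:main} on $K'$.

For Theorem~\ref{thm:pca}, apply Theorem~\ref{thm:main}(a) with $\delta^2$ a large constant multiple of $w/(\rho\sqrt N)$. The assumed bound on $N$ ensures that $\delta\le1$.

For Theorem~\ref{thm:robust}, let $\delta=C\eps\ln(1/\eps)/\rho$. If $\delta>1$ the claim is trivial, because the output always has norm $O(1)$. Otherwise apply Theorem~\ref{thm:main}(b), noting that $w(\delta)^4/(\rho\delta)^2=O(w^4/\eps^6)$. If $K=-K$, we run the algorithm on $K$ itself and use $w(\delta)\le w_v$ instead. \qed

\section{A Lower Bound in the Oracle Model}\label{sec:oracle}

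We now prove Theorem~\ref{thm:oracle}. We use the following consequence of the Bakry--\'Emery criterion.

\begin{fact}[see \cite{BGL14}]\label{fact:BE}
Suppose that a probability measure on the unit sphere of $\R^d$ has density proportional to $e^{-V}$, and that the second derivative of $V$ along every unit-speed geodesic is at least $-\lambda$, where $\lambda<d-2$. Then every $1$-Lipschitz function $f$ satisfies $\Pr[|f-\E f|\ge t]\le2e^{-(d-2-\lambda)t^2/2}$.
\end{fact}

Let $v$ be uniform on the sphere, let $\tau=\sqrt{k/d}$, and let $K=\conv(\tau P\cup\{v,-v\})$. Then $W(K)\le2\sqrt k+1$. Fix an oracle for $\tau P$, and let the oracle for $K$ give the same answer whenever that answer is correct for $K$. Let $X\in\R^{N\times d}$ be the data matrix.

\begin{lemma}\label{lem:posterior}
Except with probability $2e^{-d/800}$ over $X$, the following holds. For every $q\in\R^d$,
\[ \Pr\big[|\ip qv|>\tau\|q\|\ \big|\ X\big]\le2e^{-k/8}. \]
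\end{lemma}

\begin{proof}
Write $X=\Gamma+(\sqrt{1+\rho}-1)\Gamma vv^T$, where $\Gamma$ is a standard Gaussian matrix independent of $v$. Let $t=\sqrt d/20$. Except with probability $2e^{-t^2/2}$, we have $\|\Gamma\|_{\rm op}\le\sqrt d+\sqrt N+t$ and $\|\Gamma v\|\le\sqrt N+t$~\cite{Ver18}. Since $\sqrt N\le t$, these give $\|X\|_{\rm op}\le1.15\sqrt d$.

Fix any $X$ with $\|X\|_{\rm op}\le1.15\sqrt d$. The posterior density of $v$ is proportional to $e^{-V}$, where $V(v)=-\theta\|Xv\|^2$ and $\theta=\rho/(2+2\rho)\le1/4$. Along a geodesic through $v$ with unit tangent $a$, the second derivative of $V$ is
\[ -2\theta\big(\|Xa\|^2-\|Xv\|^2\big)\ge-0.67d. \]
For $d\ge25$ we have $d-2-0.67d\ge d/4$. The posterior is symmetric, so $\ip qv$ has mean zero. Fact~\ref{fact:BE} now gives the bound $2e^{-d\tau^2/8}$.
\end{proof}

Run the algorithm with the oracle for $\tau P$. Let $q_1,\dots,q_J$ be its queries and $\hat v$ its output, and let $n_j$ be $q_j$ minus the point of $\tau P$ nearest to it. These $2J+1$ vectors depend only on $X$ and the algorithm's coins. By Lemma~\ref{lem:posterior} and a union bound, all of them satisfy $|\ip qv|\le\tau\|q\|$, except with the probability stated in the theorem.

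Suppose that they do. Since $\tau B\subseteq\tau P$, the sets $K$ and $\tau P$ have the same support function in each direction $q_j$ and $n_j$. Equality in direction $q_j$ shows that the returned maximizer is correct for $K$. Equality in direction $n_j$ shows that the returned nearest point is correct for $K$. So the run with the oracle for $K$ is identical, and its output satisfies $|\ip{\hat v}v|\le\tau$. \qed

\section{Conclusion}

For every polyhedron with a compact formulation, structured PCA can be solved in polynomial time from $\widetilde O(w^4)$ samples, without a warm start and in the presence of outliers. The exponent is optimal under the planted clique conjecture, and oracle access to the constraint is not enough.

The optimality is in the worst case over $K$. For a $k$-dimensional subspace, for instance, our bound is about $k^2$, while $O(k)$ samples suffice. We have not optimized the logarithmic factors, or the dependence on $\eps$ in the first part of Theorem~\ref{thm:robust}. The linear programs are large, and we make no claim of practicality. Finally, our proof of Theorem~\ref{thm:dict} uses that the dual multipliers are scalars, and it does not cover general semidefinite formulations.

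\appendix
\section{Proof of Lemma~\ref{lem:good}}\label{app:good}

We write $\|\cdot\|_{\psi_1}$ and $\|\cdot\|_{\psi_2}$ for the subexponential and subgaussian norms. We first prove stability for the class associated with a fixed dictionary.

\begin{claim}\label{clm:stable}
Let $A$ be a fixed finite set of unit vectors, and let $N\ge\ln(2|A|)$. With probability at least $0.99$, the samples are $\eta$-stable for $\cF(A,L)$ with
\[ \eta=O\Big(\eps\ln(1/\eps)+L^2\sqrt{\ln(2|A|)/N}\Big), \]
where the first term is zero if $\eps=0$.
\end{claim}

\begin{proof}
Let $f_M(Y)=\ip M{Y-\rho vv^T}$, which has mean zero. In an orthonormal basis containing $v$, the vector $x$ has independent, centered, subgaussian coordinates. The Hanson--Wright inequality~\cite{Ver18} therefore gives $\|x^TMx-\E x^TMx\|_{\psi_1}=O(\|M\|_F)$. Also $|\E x^TMx-\tr M|\le\|M\|_F$, $0\le s\le1$ and $\rho\le2$. Hence $\|f_M(Y)\|_{\psi_1}=O(1)$ whenever $\|M\|_F\le2$.

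Let $\chi_1,\dots,\chi_N$ be independent random signs, and put
\[ \mathcal R=\E\sup_{M\in\cF(A,L)}\Big|\frac1N\sum_i\chi_if_M(Y_i)\Big|. \]
Since $f_M$ is linear in $M$,
\[ \mathcal R\le L^2\,\E\max_{a,b\in A}\Big|\frac1N\sum_i\chi_if_{ab^T}(Y_i)\Big|=O\Big(L^2\sqrt{\ln(2|A|)/N}\Big), \]
by Bernstein's inequality and a union bound over the $|A|^2$ pairs. By symmetrization, the expected supremum of $|\frac1N\sum_if_M(Y_i)|$ is at most $2\mathcal R$. This suffices when $\eps=0$.

If $\eps>0$, choose $t=O(\ln(1/\eps))$ so that $\E(|f_M(Y)|-t)_+=O(\eps)$ for all $M\in\cF(A,L)$. For every admissible $q$,
\[ \Big|\frac1N\sum_iq_if_M(Y_i)\Big|\le2\eps t+\frac1N\sum_i(|f_M(Y_i)|-t)_+ . \]
The map $y\mapsto(|y|-t)_+$ is $1$-Lipschitz and vanishes at $0$. By symmetrization and the contraction principle~\cite[Theorem 4.12]{LT91}, the supremum over $M$ of the last term has expectation at most $O(\eps)+4\mathcal R$. Markov's inequality completes the proof.
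\end{proof}

All dictionaries below have $\ln(2|A|)=O(\ell)$, and the hypotheses give $N\ge C\ell/4$. So the claim applies to them.

\paragraph{Proof of (i).} Apply Lemma~\ref{lem:uniform} with $\delta=r=1$ and $u=0$, and add $v$ to the dictionary with constant coefficient $1$. This shows that the formulation of $Q(0,1)$ is $(A,L)$-decomposable with $L=O(w(1)\sqrt\ell)$. By Lemma~\ref{lem:square} and Claim~\ref{clm:stable}, with probability $0.99$ the samples are $\eta$-stable for $\cM(Q(0,1))$ with
\[ \eta=O\big(\eps\ln(1/\eps)+w(1)^2\ell^{3/2}/\sqrt N\big). \]
This is at most $c\rho$ in both cases of Theorem~\ref{thm:main}. In case (b) we use $\delta\le1$ and $w(1)\le w(\delta)$.

\paragraph{Proof of (ii) and (iii) in case (b).} Apply Lemma~\ref{lem:uniform} at $v$ and at $-v$. Let $A$ consist of $v$, the two dictionaries, and the negatives of all these vectors. Let $L=O(w(\delta)\sqrt\ell)$ be at least $1$ and at least both bounds given by the lemma.

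Suppose that $r\ge\delta$ and $\dist(u,v)\le r$, say $\|u-v\|\le r$. The map defining $D(u,r)$ is one sixth of the difference of two copies of $(\Pi_K-v)/r$. So its formulation is $(A,L)$-decomposable, and $\cM(D(u,r))\subseteq\cF(A,L)$ by Lemma~\ref{lem:square}.

Taking $u=v$ and $r=\delta$ in Lemma~\ref{lem:uniform} gives $T_\delta\subseteq L\conv(A)$. Hence $U\subseteq2L\conv(A)$, and $ab^T\in\cF(A,2L)$ for all $a,b\in U$.

Thus the single class $\cF(A,2L)$, which does not depend on the data, contains every matrix in (ii) and (iii). By Claim~\ref{clm:stable}, with probability $0.99$ the samples are $\eta$-stable for it with
\[ \eta=O\big(\eps\ln(1/\eps)+w(\delta)^2\ell^{3/2}/\sqrt N\big)\le c\rho\delta. \]

\paragraph{Proof of (ii) in case (a).} Here we use the standard bound for quadratic empirical processes. It follows from~\cite[Theorem 5.5]{Dir15} and the majorizing measure theorem~\cite{Tal14}.

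\begin{fact}\label{fact:quad}
Let $X,X_1,\dots,X_N$ be i.i.d.\ random vectors with $\|\ip aX\|_{\psi_2}=O(\|a\|)$ for all $a$. Let $U\subseteq B$ and $W\ge\max\{1,W(U)\}$. Then
\[ \E\sup_{a\in U}\Big|\frac1N\sum_i\ip a{X_i}^2-\E\ip aX^2\Big|=O\Big(\frac W{\sqrt N}+\frac{W^2}N\Big). \]
\end{fact}

Our set $U$ has $W(U)\le6w(\delta)$. Take $X=\sqrt s\,x$, so that $a^TYa=\ip aX^2-s\|a\|^2$, and note that $\E|\frac1N\sum_is_i-\E s|\le N^{-1/2}$. Let $\Xi=\frac1N\sum_iY_i-\rho vv^T$. By Fact~\ref{fact:quad} and Markov's inequality, with probability $0.99$,
\[ \sup_{a\in U}|a^T\Xi a|=O\Big(\frac{w(\delta)}{\sqrt N}+\frac{w(\delta)^2}N\Big)\le\frac{c\rho\delta}2. \]
The set $U$ is convex and symmetric, so $(a\pm b)/2\in U$ for $a,b\in U$. Polarization gives $|a^T\Xi b|\le c\rho\delta$, which is condition (ii) for $\eps=0$. Condition (iii) is vacuous in this case.

In each case we used two events of probability at least $0.99$, so the lemma follows. \qed

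\end{document}
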